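\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}

\begin{document}

\title[Linear representations and Johnson filtrations]{Linear representations and Johnson filtrations of the automorphism group of a free group}
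\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F28, 20E36. Secondary 14F35, 20H05, 58E20.}
\keywords{Automorphism group of a free group, Johnson filtration, local system, harmonic map, arithmetic group.}

\begin{abstract}
We prove that, for $n\ge 3$, every finite-dimensional representation of $\Aut(F_n)$ sends the inner automorphisms to a virtually unipotent group. This establishes a conjecture of Grunewald and Lubotzky. Equivalently, a semisimple representation of $F_n$ with finite $\Aut(F_n)$-orbit has finite image, in every dimension and characteristic. We then determine the monodromy at these finite orbits. For $n\ge 4$, the liftable automorphisms act on the homology of every finite regular cover of a rose through an arithmetic group, and so do those lying in any given term of the Johnson filtration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

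\subsection{Overview}
Write $F_n$ for the free group on $n$ generators, and regard it as the group of inner automorphisms inside $\Aut(F_n)$. Formanek and Procesi \cite{FP} proved that $\Aut(F_n)$ is not linear when $n\ge 3$. They showed that any linear representation of it carries each proper free factor of $F_n$ to a virtually solvable group. Their method gives no control over $F_n$ itself, and Grunewald and Lubotzky put forward the following conjecture; see also \cite{Lu}.

\begin{conjecture}[{\cite[\S9]{GL}}]
\label{conj:gl}
If $n\ge 3$ and $\tau$ is a finite-dimensional complex representation of $\Aut(F_n)$, then $\tau(F_n)$ is virtually solvable.
\end{conjecture}

Our first main result proves this conjecture, in a stronger form.

\begin{theorem}
\label{thm:rep}
Let $n\ge 3$, let $H$ be a subgroup of finite index in $\Aut(F_n)$, and let $\tau\colon H\to \GL_d(k)$ be a representation over any field. Then $\tau(H\cap F_n)$ is virtually unipotent. In particular, it is virtually nilpotent, and it is finite if $k$ has positive characteristic.
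\end{theorem}

The bound on $n$ is sharp, because $\Aut(F_2)$ is linear \cite{Kr}.

\subsection{Finite orbits of local systems}
Let $J_n^s$ be the Andreadakis--Johnson filtration \cite{An} of $\Aut(F_n)$, so that $J^1_n=\IA_n$. Our starting point is the theorem of Papadima and Suciu \cite{PS} that $b_1(J_n^2)<\infty$ for $n\ge 5$. That conclusion has since been strengthened to finite generation \cite{EH, CEP}; for recent progress in higher degrees, in the case of surfaces, see \cite{Ga}. The proof in \cite{PS} rests on two tools. One is arithmetic symmetry \cite{DP}, which forces an invariant set of rank one local systems to be finite. The other is the action of $\IA_n$ on the homology of the universal abelian cover of a rose.

These tools suggest two non-abelian problems. Which local systems on a rose have finite orbit under $\Aut(F_n)$? And how do automorphisms act on the homology of non-abelian covers? We solve the first problem as follows. Here $\Aut(F_n)$ acts on isomorphism classes of representations by precomposition.

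\begin{theorem}
\label{thm:orbit}
Let $n\ge 3$, and let $\rho$ be a finite-dimensional semisimple representation of $F_n$ over an algebraically closed field. The $\Aut(F_n)$-orbit of $\rho$ is finite if and only if $\rho$ has finite image.
\end{theorem}

The best earlier result known to us is due to Landesman and Litt \cite[\S1.6]{LL}, who treated complex representations of dimension less than $\sqrt{\lfloor n/2\rfloor+1}$. Without a bound on the dimension, the analogous statement for mapping class groups is false \cite{KS, BKMS}.

Theorem \ref{thm:orbit} also bears on the question, raised in \cite{Lu} in connection with Wiegold's conjecture, of whether a finite simple group can be a quotient of $F_n$ by a characteristic subgroup.

\begin{corollary}
\label{cor:simple}
Fix $n\ge 3$ and $d\ge 1$. Only finitely many non-abelian finite simple groups both embed in $\GL_d$ over some field and are characteristic quotients of $F_n$.
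\end{corollary}

This fails for $n=2$, by work of Chen, Lubotzky, and Tiep \cite{CLT}.

\subsection{Johnson filtrations of finite covers}
Let $\Gamma^s$ denote the lower central series. Each characteristic subgroup $R$ of finite index in $F_n$ has its own Johnson filtration,
\[
J_R^s=\ker\big(\Aut(F_n)\to \Aut(F_n/\Gamma^{s+1}(R))\big),
\]
which equals $J_n^s$ when $R=F_n$.

\begin{corollary}
\label{cor:johnson}
Let $n\ge 3$. For every finite-dimensional representation $\tau$ of $\Aut(F_n)$, there are $R$ and $s$ such that $\tau(\Gamma^{s+1}(R))=1$, and such that $\tau(J_R^s)$ centralizes $\tau(F_n)$.
\end{corollary}

Conversely, each group $\Aut(F_n)/J_R^s$ is linear over $\Z$, since it acts faithfully on a polycyclic-by-finite group \cite{Se}. Thus these filtrations account for everything that linear representations can detect about the action of $\Aut(F_n)$ on $F_n$.

\subsection{Homology of finite covers}
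Let $\pi\colon F_n\to G$ be an epimorphism onto a finite group, with kernel $R$. Put $\Lambda=\Q G$ and $W=H_1(R,\Q)$. The finite-index subgroup
\[
\Aut(F_n,\pi)=\{\phi\in\Aut(F_n)\mid \pi\circ\phi=\pi\}
\]
acts $\Lambda$-linearly on $W$. Let $\Theta$ be its image. Let $\SL_\Lambda(W)$ be the group of $\Lambda$-linear automorphisms with reduced norm $1$ on every isotypic component. Finally, let $W'$ be the sum of the non-trivial isotypic components.

\begin{theorem}
\label{thm:arith}
For $n\ge 4$ and every $\pi$, the following hold.
\begin{enumerate}
\item \label{a1} The group $\Theta$ is commensurable with the arithmetic group
\[
\SL_\Lambda(W)\cap\GL(H_1(R,\Z)).
\]
\item \label{a2} For each $s\ge 1$, the image of $J_n^s\cap\Aut(F_n,\pi)$ in $\GL(W')$ is commensurable with an arithmetic subgroup of $\SL_\Lambda(W')$.
\end{enumerate}
\end{theorem}

Part \eqref{a1} is the main theorem of \cite{GL} in the case when $R$ contains a primitive element. That hypothesis is far from holding in general. Indeed, Malestein and Putman \cite{MP} found covers with an isotypic component on which all suitable powers of Nielsen transvections act trivially. For arbitrary $\pi$ and $n\ge 3$, Farb and Hensel \cite{FH2} showed that $\Theta$ has no non-zero finite orbit in $W$. In that range we prove that $\Theta$ spans $\End_\Lambda(W)$ (Theorem \ref{thm:span}). It follows that their upper bound for primitive homology \cite{FH1} is attained (Corollary \ref{cor:prim}).

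\subsection{Methods}
The proof of Theorem \ref{thm:orbit} has two steps. The first is an eigenvalue computation, which sharpens \cite{FP} by using a subgroup introduced by Gersten \cite{Ge}. It shows that proper free factors have virtually unipotent image.

In the second step, we view $F_n$ as the fundamental group of a punctured sphere, and pinch a curve whose two sides are proper free factors. Since the orbit is finite, the associated adjoint local system extends over the whole family of spheres. The energy of a pluriharmonic map is constant along the fibers, and it tends to zero as the curve is pinched. This gives boundedness at the archimedean places, and a theorem of Katzarkov and Eyssidieux handles the other places. The use of pluriharmonic maps along reducible curves comes from work on the Shafarevich conjecture \cite{KR, Ey}. For the variation of energy with the complex structure, compare \cite{To}.

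The proof of Theorem \ref{thm:arith} is independent of this. Its main new ingredient is Lemma \ref{lem:key}, which assembles a $G$-module from modules over the images of the corank one free factors. We also adapt an argument of Boggi, Putman, and Salter \cite{BPS}, and we finish, as in \cite{GL}, with a theorem of Vaserstein.

\subsection{Organization of the paper}
Sections \ref{sect:factors}--\ref{sect:finite} form the first part of the paper, and prove Theorems \ref{thm:rep} and \ref{thm:orbit} and their corollaries. Sections \ref{sect:covers} and \ref{sect:arith} form the second part, and prove Theorem \ref{thm:arith}. Throughout, $F=F_n$ and $n\ge 3$.

\section{Proper free factors}
\label{sect:factors}

In this section we restrict a representation with finite orbit to the proper free factors of $F$. Representations are finite-dimensional, over an algebraically closed field $k$.

\subsection{Quasi-unipotent groups}
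An operator is \emph{quasi-unipotent} if all its eigenvalues are roots of unity. We will use the following classical fact.

\begin{lemma}
\label{lem:burnside}
Let $H<\GL(V)$ be a finitely generated group of quasi-unipotent operators. Then $H$ acts through a finite group on each composition factor of $V$. Hence $H$ is virtually unipotent, and it is finite if $V$ is semisimple or if $k$ has positive characteristic.
\end{lemma}

\begin{proof}
The matrix entries lie in a finitely generated field. Only finitely many roots of unity have degree at most $\dim V$ over that field. So the trace on a composition factor takes finitely many values. By Burnside's theorem, the image of $H$ spans the endomorphism algebra of the factor, so an element is determined by its traces against finitely many fixed elements of $H$. The image is therefore finite. In positive characteristic, a finitely generated unipotent group is nilpotent and torsion, hence finite.
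\end{proof}

\subsection{Eigenvalues}
Call a representation $\rho$ of $F$ \emph{invariant} if $\rho\circ\phi\cong\rho$ for all $\phi\in\Aut(F)$.

\begin{prop}
\label{prop:qu}
If $\rho$ is invariant and $w$ lies in a proper free factor of $F$, then $\rho(w)$ is quasi-unipotent.
\end{prop}

\begin{proof}
Fix a group homomorphism $\ell\colon k^\times\to\R$. For commuting operators $S$ and $T$, with simultaneous eigenvalues $(s_i,t_i)$, put
\[
\langle S,T\rangle=\sum_i \ell(s_i)\ell(t_i),\qquad \|S\|^2=\langle S,S\rangle .
\]
Every element of infinite order in $k^\times$ is detected by some $\ell$. So it suffices to show that $\|\rho(w)\|=0$.

Suppose that $\phi(w)=w$ and $\phi(x)=w^jx$, where $x\in F$ and $j\ne0$. Choose $T$ with $T\rho(g)T^{-1}=\rho(\phi(g))$ for all $g\in F$. Then $T$ commutes with $\rho(w)$, and $\rho(x)T\rho(x)^{-1}=\rho(w)^{-j}T$. Conjugate operators have the same norm, so
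\begin{equation}
\label{eq:norm}
2\langle T,\rho(w)\rangle=j\,\|\rho(w)\|^2 .
\end{equation}

First let $w=x_1$ belong to a basis $x_1,\dots,x_n$. Let $\phi$ send $x_2$ to $x_1x_2$ and $x_3$ to $x_1^2x_3$, fixing the other generators. Then \eqref{eq:norm} holds for both $j=1$ and $j=2$, with the same $T$. Hence $\|\rho(w)\|=0$, and primitive elements are quasi-unipotent.

In general, write $F=B*\langle x\rangle$ with $w\in B$. Let $\phi$ fix $B$ and send $x$ to $wx$. Then $\rho(B)$ preserves each generalized eigenspace $V_\lambda$ of $T$, and
\[
\langle T,\rho(w)\rangle=\sum_\lambda \ell(\lambda)\,\ell\big(\det\rho(w)|_{V_\lambda}\big).
\]
The character $b\mapsto\det\rho(b)|_{V_\lambda}$ of $B$ has finite order, because $B$ is generated by primitive elements of $F$. So the sum vanishes, and \eqref{eq:norm} finishes the proof.
\end{proof}

\subsection{The enveloping algebra}
\label{subsec:alg}
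Now let $\rho$ be semisimple, with finite orbit. Let $V_1,\dots,V_r$ be the distinct irreducible constituents of the members of the orbit. To prove that $\rho$ has finite image, we may replace it by $V_1\oplus\dots\oplus V_r$, which is invariant.

The span of $\rho(F)$ is then the algebra $\A=\prod_i\End(V_i)$. The kernel of $kF\to\A$ is preserved by $\Aut(F)$. We thus obtain an action by algebra automorphisms,
\begin{equation}
\label{eq:sigma}
\sigma\colon\Aut(F)\to\GL(\A),\qquad \sigma(\phi)(\rho(g))=\rho(\phi(g)).
\end{equation}
The restriction of $\sigma$ to $F$ is $\bigoplus_i V_i\otimes V_i^*$, which is semisimple in characteristic zero. By Proposition \ref{prop:qu} and Lemma \ref{lem:burnside}, the group $\sigma(B)$ is virtually unipotent for each proper free factor $B$.

\section{A family of punctured spheres}
\label{sect:family}

Next, we use $\sigma$ to define a local system on an algebraic surface, and we examine its monodromy at infinity.

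\subsection{The surface and its boundary}
Choose distinct points $p_1=0,p_2,\dots,p_{n-1}$ in $\C$, and put
\[
\Sigma=\C\setminus\{p_1,\dots,p_{n-1}\},\qquad X=\{(t,z)\in\Sigma\times\Sigma\mid z\ne t\}.
\]
The projection $q(t,z)=t$ is a fiber bundle, with fibers $C_t=\Sigma\setminus\{t\}$. We identify $F$ with the fundamental group of a fiber, which is a normal subgroup of $\pi_1(X)$. Conjugation gives a homomorphism $\pi_1(X)\to\Aut(F)$. Composing it with \eqref{eq:sigma} gives a representation of $\pi_1(X)$, which we again call $\sigma$.

Let $\overline{X}$ be the blow-up of $\PP^1\times\PP^1$ at the points $(p,p)$, for $p\in\PP^1\setminus\Sigma$. Then $D=\overline{X}\setminus X$ is a simple normal crossing divisor. The meridians of its horizontal components are the loops around the $n+1$ punctures of a fiber. These are primitive elements of $F$.

Over each $p$ there are two vertical components: the strict transform $Z$ of $\{t=p\}$, and the exceptional curve $Z'$. For $t$ near $p$, a loop $\delta$ enclosing $p$ and $t$ cuts $C_t$ into an outer piece $Q$ and an inner piece $Q'$. Place the basepoint on $\delta$. The groups $\pi_1(Q)$ and $\pi_1(Q')$ generate $F$. They are free factors of ranks $n-1$ and $2$, and so both are proper.

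Take $p=0$; the other points are treated in the same way. Near $Z\cap Z'$ we have coordinates $(z,t/z)$. The meridian $\mu$ of $Z$ rotates $t$ and keeps $z$ fixed, so it centralizes $\pi_1(Q)$. The meridian $\mu'$ of $Z'$ rotates $t$ and keeps $z/t$ fixed, so it centralizes $\pi_1(Q')$. These two meridians commute, and $\mu'=\delta\mu$.

\subsection{Monodromy at infinity}

\begin{lemma}
\label{lem:mer}
The representation $\sigma$ has the following properties.
\begin{enumerate}
\item \label{m1} Every meridian of $D$ has quasi-unipotent image.
\item \label{m2} If $\sigma(B)$ is finite for each proper free factor $B$, then every meridian has image of finite order.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear for horizontal components. For the vertical ones, choose $m\ge1$ such that $\sigma(\delta)^m$ is unipotent. Then $\sigma(\mu)^m$ and $\sigma(\mu')^m$ have the same semisimple part $s$, which is an algebra automorphism of $\A$. It fixes every vector fixed by $\sigma(\mu)$ or by $\sigma(\mu')$. Hence it fixes $\rho(\pi_1Q)$ and $\rho(\pi_1Q')$, and these generate $\A$. Thus $s=1$, which proves \eqref{m1}.

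In case \eqref{m2}, we may assume that $\sigma(\delta)^m=1$. Then $\sigma(\mu)^m=\sigma(\mu')^m$, and this automorphism itself fixes a generating set of $\A$.
\end{proof}

\section{Energy and unitarity}
\label{sect:energy}

In this section we work over $\C$, and show that the monodromy along the fibers of $X$ is unitary.

\subsection{Energy on a punctured curve}
Let $Y=\GL_N(\C)/U(N)$, a simply connected symmetric space of non-positive curvature. Let $C$ be a compact Riemann surface with finitely many points removed, carrying a rank $N$ local system. A Hermitian metric on the local system is the same thing as an equivariant map $v$ from the universal cover of $C$ to $Y$. For brevity, we speak of maps on $C$. The energy $E(v)=\int_C|dv|^2$ is conformally invariant. Let $E(C)$ be its infimum over all locally Lipschitz maps.

We view each end of $C$ as a half-cylinder $[0,\infty)\times S^1$, with coordinates $(r,\vartheta)$.

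\begin{lemma}
\label{lem:glue}
Let $v_1$ and $v_2$ be maps of finite energy on a half-cylinder, for the same local system. Let $v_2^T(r,\vartheta)$ denote either $v_2(r,\vartheta)$ or $v_2(3T-r,\vartheta)$. There are maps on $[T,2T]\times S^1$ which agree with $v_1$ at $r=T$ and with $v_2^T$ at $r=2T$, and whose energy tends to $0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
The tails of the energy integrals tend to zero. By the Cauchy--Schwarz inequality, it follows that
\[
\int_{S^1} d\big(v_i(r,\vartheta),v_i(0,\vartheta)\big)^2\,d\vartheta=o(r)\qquad(i=1,2).
\]
Hence the integral of $d(v_1,v_2^T)^2$ over $[T,2T]\times S^1$ is $o(T^2)$. Let $v(r,\vartheta)$ be the point at fraction $r/T-1$ of the geodesic from $v_1(r,\vartheta)$ to $v_2^T(r,\vartheta)$. Convexity of the distance in $Y$ gives
\[
|dv|\le |dv_1|+|dv_2^T|+T^{-1}d(v_1,v_2^T).
\]
Each of the three terms tends to zero in $L^2([T,2T]\times S^1)$.
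\end{proof}

\begin{lemma}
\label{lem:min}
If $u$ is a harmonic map of finite energy on $C$, then $E(u)=E(C)$.
\end{lemma}

\begin{proof}
Let $v$ have finite energy. Using Lemma \ref{lem:glue}, form a map which equals $v$ on the core and where $r\le T$, and equals $u$ where $r\ge 2T$. Its energy is at most $E(v)+o(1)$. By convexity, $u$ minimizes energy among the maps which agree with it outside a compact set. Hence $E(u)\le E(v)$.
\end{proof}

\begin{lemma}
\label{lem:zero}
If the monodromy group on $C$ is virtually unipotent, then $E(C)=0$.
\end{lemma}

\begin{proof}
Filter the local system by flat subbundles $L_1\subset L_2\subset\cdots$, whose quotients $L_j/L_{j-1}$ have finite monodromy. Choose flat metrics $h_j$ on the quotients. Choose also a smooth splitting of the filtration, invariant under translation along the ends. The flat connection then takes the form $\nabla^0+\alpha$. Here $\nabla^0$ preserves each summand and its metric, while $\alpha$ strictly lowers the index $j$ and is bounded in the cylindrical metric.

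Let $r\ge0$ be a smooth function on $C$ which is the cylindrical coordinate far out on each end. For $a\ge1$, put $f=a+r$ and $h=\bigoplus_j f^{2j}h_j$. Both $|df|/f$ and $|\alpha|_h$ are $O(1/f)$, uniformly in $a$. So the energy of $h$ is at most a constant times $\int_C f^{-2}$, which is $O(1/a)$.
\end{proof}

\subsection{Pluriharmonic metrics}
Fix a K\"ahler metric $\omega$ of Poincar\'e type on $X$. It is complete, has finite volume, and dominates a smooth metric on $\overline{X}$. We use the following existence theorem, which holds for the complement of any simple normal crossing divisor in a smooth projective variety.

\begin{theorem}[\cite{JZ}, {\cite[Part 5]{Mo}}]
\label{thm:jz}
Let $\sigma\colon\pi_1(X)\to\GL_N(\C)$ be semisimple, and suppose that the meridians of $D$ have quasi-unipotent images. Then there is a $\sigma$-equivariant pluriharmonic map $u\colon\widetilde{X}\to Y$ which has finite energy with respect to $\omega$.
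\end{theorem}

In the language of \cite{Mo}, this is the tame, pure imaginary pluriharmonic metric. The hypothesis on meridians makes the residues of its Higgs field nilpotent, and then the Higgs field is bounded with respect to $\omega$; compare \cite{Si}.

\begin{prop}
\label{prop:unitary}
Let $\sigma\colon\pi_1(X)\to\GL_N(\C)$ be a representation whose restriction to $F$ is semisimple. Suppose that the meridians of $D$ have quasi-unipotent images, and that the proper free factors of $F$ have virtually unipotent images. Then $\sigma(F)$ preserves a positive definite Hermitian form.
\end{prop}

\begin{proof}
Replacing $\sigma$ by its semisimplification does not change its restriction to $F$. So we may take $u$ as in Theorem \ref{thm:jz}.

\emph{Step 1: $E(C_t)$ is constant.}
Let $\eta$ be the $(1,1)$-form $i\langle\partial u,\bar\partial u\rangle$, scaled so that its integral over a complex curve is the energy of $u$ on that curve. This form is semipositive. It is closed because $u$ is pluriharmonic, and $\int_X\eta\wedge\omega<\infty$ because $u$ has finite energy. The function $e(t)=\int_{C_t}\eta$ is therefore locally integrable on $\Sigma$.

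Since $\omega$ is complete, there are compactly supported functions $0\le\chi_j\le1$ on $X$ with $\chi_j\to1$ and $\sup|d\chi_j|\to0$. Let $\beta$ be a compactly supported $1$-form on $\Sigma$. The forms $q^*\beta$ and $q^*d\beta$ are bounded with respect to $\omega$. Stokes' theorem gives
\[
\int_\Sigma e\,d\beta=\lim_j\int_X\chi_j\,\eta\wedge q^*d\beta
=-\lim_j\int_X d\chi_j\wedge\eta\wedge q^*\beta=0 .
\]
So $e$ agrees almost everywhere with a constant $e_0$. The restriction of $u$ to each fiber is harmonic. By Lemma \ref{lem:min}, $E(C_t)=e_0$ for almost all $t$. Nearby fibers are related by quasiconformal maps with dilatation close to $1$, so $E(C_t)$ is continuous in $t$. Thus $E(C_t)=e_0$ for all $t$.

\emph{Step 2: the constant is zero.}
Let $t\to0$ along the positive real axis. Fix $\varepsilon>0$ smaller than $|p_2|,\dots,|p_{n-1}|$. The part $\{|z|\ge 2t\}$ of $C_t$ is a subset of $\Sigma$. In the coordinate $z/t$, the part $\{|z|\le\varepsilon\}$ is a subset of $\Sigma'=\C\setminus\{0,1\}$. The two parts overlap in a cylinder of length $3T=\log(\varepsilon/2t)$.

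The induced local systems on $\Sigma$ and $\Sigma'$ do not depend on $t$. Their monodromy groups are $\sigma(\pi_1Q)$ and $\sigma(\pi_1Q')$, which are virtually unipotent. By Lemma \ref{lem:zero}, both curves carry maps of arbitrarily small energy. Join two such maps across the middle third of the cylinder, using Lemma \ref{lem:glue}. We obtain $E(C_t)\to0$, and so $e_0=0$.

Consequently, $u$ is constant on some fiber. Its value is a Hermitian form preserved by $\sigma(F)$.
\end{proof}

\section{Finiteness of the image}
\label{sect:finite}

We now treat the non-archimedean places, and complete the first part of the paper.

\subsection{Bounded monodromy}
The next theorem comes from the theory of harmonic maps to buildings \cite{GS}. It is due to Katzarkov \cite{Ka} and Eyssidieux \cite{Ey}. For this formulation, see \cite[Theorem H]{CDY}.

\begin{theorem}
\label{thm:ke}
Let $M$ be a smooth complex projective variety, let $K$ be a non-archimedean local field of any characteristic, and let $\sigma\colon\pi_1(M)\to\GL_N(K)$ be a reductive representation. Let $Z\subset M$ be a connected, Zariski closed subset. If $\sigma$ has bounded monodromy on the normalization of each irreducible component of $Z$, then it has bounded monodromy on $Z$.
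\end{theorem}

\begin{prop}
\label{prop:bounded}
Let $K$ be a non-archimedean local field, and let $\sigma\colon\pi_1(X)\to\GL_N(K)$ be a representation. Suppose that the meridians of $D$ and the proper free factors of $F$ have finite images. Then all eigenvalues of elements of $\sigma(F)$ have absolute value $1$.
\end{prop}

\begin{proof}
After a finite extension of $K$, we may replace $\sigma$ by its semisimplification and assume that it is reductive.

Let $Z$ and $Z'$ be the vertical components over $t=0$. Consider the local fundamental groups of $X$ at the points of $D$, together with $\langle\pi_1Q,\mu\rangle$ and $\langle\pi_1Q',\mu'\rangle$. These subgroups fall into finitely many conjugacy classes, and each has finite image. The group $\sigma(\pi_1X)$ is finitely generated and linear, hence residually finite. So there is a normal subgroup $\Pi$ of finite index in $\pi_1(X)$ whose intersection with each of these subgroups lies in $\ker\sigma$.

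Let $X_1\to X$ be the corresponding cover. Choose a smooth projective compactification $M$ of $X_1$, such that the cover extends to a morphism $f\colon M\to\overline{X}$. The local system on $X_1$ has trivial monodromy near every point of $M$, so it extends to $M$.

Let $C$ be an irreducible component of $f^{-1}(Z\cup Z')$. We claim that the monodromy on its normalization is trivial. Suppose first that $f(C)$ is a point. The local system is trivial over a small neighborhood of that point, by the choice of $\Pi$. Suppose next that $f(C)=Z$. Let $U$ be a tubular neighborhood of the part of $Z$ lying on no other component of $D$. The group $\pi_1(U\cap X)$ is generated by $\pi_1(Q)$ and $\mu$, so the local system is trivial on $f^{-1}(U)$. This set contains all but finitely many points of $C$, and the claim follows. The case $f(C)=Z'$ is the same.

By Theorem \ref{thm:ke}, the monodromy is bounded on each connected component of $f^{-1}(Z\cup Z')$. These components have disjoint neighborhoods which deformation retract onto them. For small $t$, those neighborhoods cover $f^{-1}(C_t)$. Each component of $f^{-1}(C_t)$ has fundamental group $F\cap\Pi$. Hence $\sigma(F\cap\Pi)$ is bounded, and so is $\sigma(F)$.
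\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
There are only finitely many homomorphisms from $F$ to a given finite group, so finite image implies finite orbit.

For the converse, define $\sigma$ as in \S\ref{subsec:alg}. The group $\sigma(\pi_1X)$ is defined over a finitely generated field $k_0$. In characteristic zero, Lemma \ref{lem:mer}\eqref{m1} and Proposition \ref{prop:unitary} show that $\sigma(F)$ is unitary under every embedding of $k_0$ into $\C$. A virtually unipotent group of unitary operators is finite. Thus every proper free factor has finite image under $\sigma$. In positive characteristic, the same conclusion follows from Lemma \ref{lem:burnside}. In both cases, the meridians have finite image, by Lemma \ref{lem:mer}\eqref{m2}.

Suppose that some element of $\sigma(F)$ has an eigenvalue $\lambda$ of infinite order. Enlarge $k_0$ so that it contains $\lambda$. By \cite[Lemma 4.1]{Ti}, the field $k_0$ embeds into a local field in which $|\lambda|\ne1$. If this field is archimedean, we contradict Proposition \ref{prop:unitary}. Otherwise, we contradict Proposition \ref{prop:bounded}. So $\sigma(F)$ consists of quasi-unipotent operators.

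It follows that, for $g\in F$, all ratios of eigenvalues of $\rho(g)$ on a given $V_i$ are roots of unity. The determinant of $\rho(g)$ on $V_i$ is also a root of unity, by Proposition \ref{prop:qu} applied to a basis. Hence $\rho(g)$ is quasi-unipotent, and Lemma \ref{lem:burnside} shows that $\rho(F)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
After extending scalars and inducing, we may assume that $k$ is algebraically closed and $H=\Aut(F)$. The restriction of $\tau$ to $F$ is invariant, and so is its semisimplification. The latter has finite image, by Theorem \ref{thm:orbit}. Its kernel acts unipotently in $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:johnson}]
By Theorem \ref{thm:rep}, there is a characteristic subgroup $R$ of finite index with $\tau(R)$ unipotent. Then $\tau(\Gamma^{s+1}(R))=1$ for some $s$. For $\phi\in J^s_R$ and $g\in F$, the commutator of $\phi$ and $g$ is $\phi(g)g^{-1}$, which lies in $\Gamma^{s+1}(R)$.
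\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
Suppose there are infinitely many such groups $S_i$. Each has a faithful irreducible representation of dimension at most $d$, over an algebraically closed field. Pull it back to a representation $\rho_i$ of $F$.

The index $2$ subgroup of $\Aut(F)$ of determinant $1$ is perfect. The outer automorphism group of $S_i$ is solvable, by the classification of finite simple groups. So this subgroup fixes the class of every $\rho_i$. A non-principal ultraproduct of the $\rho_i$ is then irreducible, with finite orbit. By Theorem \ref{thm:orbit}, its image is a finite group. That group is finitely presented, so infinitely many $S_i$ are quotients of it. This is a contradiction.
\end{proof}

\section{The homology of a finite cover}
\label{sect:covers}

We turn to the second part of the paper. In this section we show that $\Theta$ spans $\End_\Lambda(W)$. Fix $\pi\colon F\to G$, and write $g$ for $\pi(g)$ when working in $\Lambda$.

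\subsection{Fox calculus}
Let $P$ be the free $\Lambda$-module on $dx_1,\dots,dx_n$, where $x_1,\dots,x_n$ is a basis of $F$. Extend $d$ to $F$ by the rule $d(gh)=dg+g\,dh$. Then $W$ is the kernel of the map $P\to\Lambda$ sending $dg$ to $g-1$, and the class of $r\in R$ is $dr$. In particular, $W\cong\Q\oplus\Lambda^{n-1}$. An automorphism $\phi\in\Aut(F,\pi)$ acts on $P$ by $dg\mapsto d\phi(g)$.

For a free factor $B$, put $\Lambda_B=\Q[\pi(B)]$, and let $e_B$ be the averaging idempotent of $\pi(B)$. Let $W_B^0\subset W$ be the $\Q$-span of the classes $dr$ with $r\in R\cap B$. Put
\[
W_B=\Lambda W_B^0\cong\Lambda\otimes_{\Lambda_B}W^0_B .
\]

Let $B_i=\langle x_j\mid j\ne i\rangle$ and $e_i=e_{B_i}$. Let $c_i\colon W\to\Lambda$ be the coefficient of $dx_i$, so that $W_{B_i}=\ker c_i$. For $u\in W$, define $\xi_i(u)\in\End_\Lambda(W)$ by $\xi_i(u)(w)=c_i(w)u$. Then
\begin{equation}
\label{eq:comp}
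\xi_j(v)\circ\xi_i(u)=\xi_i(c_j(u)v).
\end{equation}
For $r\in R\cap B_i$, the transvection $x_i\mapsto rx_i$ lies in $\Aut(F,\pi)$, and it acts as $1+\xi_i(dr)$.

Multiplying the relation $\sum_j c_j(w)(x_j-1)=0$ on the right by $e_i$ gives
\begin{equation}
\label{eq:zero}
\xi_i(u)=0\quad\text{for all } u\in(x_i-1)e_iW.
\end{equation}
For $i\neq j$, put $\cc_{ij}=c_j(W^0_{B_i})$ and $A=B_i\cap B_j$. An element $c\in\Lambda_{B_i}$ lies in $\cc_{ij}$ precisely when $c(x_j-1)\in\Lambda_{B_i}(1-e_A)$. Thus $\cc_{ij}$ is the left annihilator of $(x_j-1)e_A$ in $\Lambda_{B_i}$.

\subsection{Generation by free factors}
The next proposition adapts an argument from \cite{BPS}.

\begin{prop}
\label{prop:gen}
The space $W$ is the sum of the subspaces $W_B^0$, where $B$ ranges over the free factors of corank one.
\end{prop}

\begin{proof}
Suppose that $z\in H^1(R,\Q)$ vanishes on all these subspaces. View $F$ as the fundamental group of the plane with $n$ punctures. Let $S$ be the closed surface obtained by compactifying the cover defined by $R$. Loops around the $n+1$ punctures are primitive, so $z$ extends to $S$.

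Let $N\subset H_1(S,\Q)$ be spanned by the components of the preimages of all simple closed curves $\delta$ enclosing two of the $n$ punctures. The two sides of such a curve are proper free factors. So $z$ vanishes on $N$, and also on the complement in $S$ of the preimage of $\delta$. The Poincar\'e dual of $z$ therefore lies in $N\cap N^\perp$, where $\perp$ refers to the intersection form.

The pure braids lying in $\Aut(F,\pi)$ form the fundamental group of a finite cover of configuration space. Their action on $H_1(S,\Q)$ is the monodromy of a smooth projective family of curves over that cover. It is semisimple, by Deligne's theorem \cite[4.2.6]{De}. The $|G|$-th powers of the Dehn twists about the curves $\delta$ generate a normal subgroup $\Delta$, which thus also acts semisimply.

Each such power acts by
\[
h\mapsto h+m\sum_c\langle h,c\rangle c,
\]
where $m\ne 0$ and $c$ runs over the components of the preimage of $\delta$. The difference between this operator and the identity has the span of these $c$ as its image. Hence the $\Delta$-invariants are $N^\perp$, and the $\Delta$-coinvariants are $H_1(S,\Q)/N$. By semisimplicity, $N\cap N^\perp=0$, and so $z=0$.
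\end{proof}

\subsection{Assembling submodules}
All modules below are finite-dimensional over $\Q$.

\begin{lemma}
\label{lem:pos}
Let $K$ be a finite group, generated by a subgroup $H$ and an element $x$. Let $e_K$ and $e_H$ be the averaging idempotents. For every $\Q K$-module $M$,
\[
(1-e_K)M=(1-e_H)M\oplus(x-1)e_HM.
\]
\end{lemma}

\begin{proof}
Choose an invariant inner product. If $v\in e_HM$ and $(x-1)v\in(1-e_H)M$, then $\langle xv-v,v\rangle=0$, and so $xv=v$. Hence the sum is direct. The kernel of $x-1$ on $e_HM$ is $e_KM$, so the two sides have the same dimension.
\end{proof}

\begin{lemma}
\label{lem:key}
Let $M$ be a $\Lambda$-module, with $\Q$-subspaces $N_1,\dots,N_n$. Suppose that
\[
\cc_{ij}N_j\subset N_i\quad\text{for all } i\ne j,\qquad (x_i-1)e_iM\subset N_i\quad\text{for all } i.
\]
Let $S_i$ be the largest $\Lambda_{B_i}$-submodule contained in $N_i$. Then there is a $\Lambda$-submodule $S\subset\bigcap_iN_i$ which contains $(1-e_i)S_i$ for every $i$.
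\end{lemma}

\begin{proof}
Fix $i\ne j$, and put $A=B_i\cap B_j$. Since $\cc_{ij}$ is a left ideal of $\Lambda_{B_i}$, we have $\cc_{ij}S_j\subset S_i$. So the image $L$ of $S_j$ in $\overline{M}=M/S_i$ is killed by $\cc_{ij}$. This ideal is the left annihilator of $(x_j-1)e_A$ in a semisimple algebra, and therefore $L\subset(x_j-1)e_A\overline{M}$.

Now $L$ is a $\Lambda_A$-module, so $(1-e_A)L=0$ by Lemma \ref{lem:pos}. In other words, $(1-e_A)S_j\subset S_i$. By symmetry,
\[
(1-e_A)S_i=(1-e_A)S_j .
\]
It follows that the subspace $T_k=(x_k-1)S_i$ does not depend on the choice of $i\ne k$.

Put $S=\sum_kT_k$. Given $k$ and $l$, choose $i\notin\{k,l\}$, which is possible because $n\ge3$. Then $T_k\subset S_i$, and so $(x_l-1)T_k\subset T_l$. Thus $S$ is a $\Lambda$-submodule. Since $x_k$ has finite order in $G$, we have $(x_k-1)T_k=T_k$. It follows that $(x_k-1)S=T_k$, and that $S$ has no trivial summand. Therefore
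\[
(1-e_i)S=\sum_{k\ne i}T_k=(1-e_i)S_i\subset N_i .
\]
Finally, Lemma \ref{lem:pos} gives $S=(1-e_i)S+(x_i-1)e_iS\subset N_i$.
\end{proof}

\subsection{Irreducibility}

\begin{theorem}
\label{thm:span}
For $n\ge3$, every subgroup of finite index in $\Theta$ spans $\End_\Lambda(W)$ over $\Q$.
\end{theorem}

\begin{proof}
Let $\E$ be the span of such a subgroup. Let $J\subset W$ be the largest submodule with $\Hom_\Lambda(W,J)\subset\E$. Fix a basis of $F$, and put
\[
N_i=\{u\in W\mid\xi_i(u)\in\E\}.
\]
Taking powers of transvections shows that $W^0_{B_i}\subset N_i$. By \eqref{eq:comp} and \eqref{eq:zero}, Lemma \ref{lem:key} applies with $M=W$. Let $S$ be the resulting submodule. Every homomorphism $W\to S$ extends to $P$, and so has the form $\sum_i\xi_i(u_i)$ with $u_i\in S$. Hence $S\subset J$. In particular,
\[
(1-e_i)W^0_{B_i}\subset J\quad\text{for all }i.
\]

The quotient $W^0_{B_i}/(1-e_i)W^0_{B_i}$ is $H_1(B_i,\Q)$. It is spanned by the classes $d(x_j^{m})$, where $j\ne i$ and $m=|G|$. Modulo $J$, the class $d(x_j^m)$ is fixed by $\pi(B_l)$ for every $l\ne j$. These subgroups generate $G$. So $G$ acts trivially on the image of $W^0_{B_i}$ in $W/J$.

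The basis was arbitrary. By Proposition \ref{prop:gen}, the module $W/J$ is trivial, and so $\E$ contains $\End_\Lambda(W')$. The remaining isotypic component is $H_1(F,\Q)$, on which $\Theta$ acts through a subgroup of finite index in $\GL_n(\Z)$. Any such subgroup spans the matrix algebra.
\end{proof}

\begin{corollary}
\label{cor:prim}
For $n\ge3$, the subspace of $H_1(R,\C)$ spanned by the powers of primitive elements lying in $R$ is a sum of isotypic components. The component of an irreducible $G$-module $V$ occurs if and only if some primitive element fixes a non-zero vector of $V$.
\end{corollary}

\begin{proof}
The subspace is invariant under both $G$ and $\Theta$, so the first claim follows from Theorem \ref{thm:span}. For the second, note that $d(x^m)=(1+x+\dots+x^{m-1})\,dx$.
\end{proof}

\section{Arithmeticity}
\label{sect:arith}

In this last section we assume that $n\ge4$, and we find elementary matrices in $\Theta$. Say that a square-zero endomorphism $\xi$ of $W$ is \emph{realized} if $1+m\xi\in\Theta$ for some integer $m\ge1$. In a vector space of endomorphisms with zero products, the realized ones form a $\Q$-subspace. Moreover, if $\xi^2=\zeta^2=\xi\zeta=0$, then
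\begin{equation}
\label{eq:comm}
(1+\zeta)(1+\xi)(1-\zeta)(1-\xi)=1+\zeta\xi .
\end{equation}
So $\zeta\xi$ is realized whenever such $\xi$ and $\zeta$ are.

\subsection{A full unipotent radical}

\begin{prop}
\label{prop:radical}
Let $B$ be a free factor of corank one. Every $\xi\in\End_\Lambda(W)$ with $\xi(W)\subset W_B\subset\ker\xi$ is realized.
\end{prop}

\begin{proof}
Choose a basis in which $B$ is one of the $B_i$. The endomorphisms in question are the $\xi_i(u)$ with $u\in W_{B_i}$. Put
\[
M_i=\{u\in W_{B_i}\mid \xi_i(u)\text{ is realized}\},\qquad
N_i=\{a\in\Lambda\mid aW^0_{B_i}\subset M_i\}.
\]
We must show that $N_i=\Lambda$. Transvections give $\Lambda_{B_i}\subset N_i$, and \eqref{eq:zero} gives $(x_i-1)e_i\Lambda\subset N_i$.

An element $\phi\in\Aut(F,\pi)$ which preserves $B_i$ and fixes $x_i$ conjugates $\xi_i(u)$ to $\xi_i(\phi u)$. Apply Theorem \ref{thm:span} to the group $B_i$, whose rank is at least $3$. It shows that $M_i$ is stable under $1\otimes\End_{\Lambda_{B_i}}(W^0_{B_i})$. Consequently, if $u_0\in W^0_{B_i}$ generates a free $\Lambda_{B_i}$-module, then
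\begin{equation}
\label{eq:test}
a\in N_i\iff au_0\in M_i .
\end{equation}

Now let $j\ne i$ and $A=B_i\cap B_j$. Since $A$ has rank at least $2$, some $u_0\in W_A^0$ generates a free $\Lambda_A$-module. It then generates a free $\Lambda_{B_i}$-module as well. Take $a\in N_j$ and $v\in W^0_{B_i}$. Both $\xi=\xi_i(v)$ and $\zeta=\xi_j(au_0)$ are realized, and $\xi\zeta=0$ because $c_i(u_0)=0$. By \eqref{eq:comp} and \eqref{eq:comm}, we get $c_j(v)au_0\in M_i$. In view of \eqref{eq:test}, this proves that $\cc_{ij}N_j\subset N_i$.

Apply Lemma \ref{lem:key} with $M=\Lambda$. We obtain a left ideal contained in every $N_i$ and containing every $x_k-1$. So $N_i$ contains the augmentation ideal. It also contains $1$, and hence $N_i=\Lambda$.
\end{proof}

\subsection{Elementary matrices}
Fix a simple factor $M_d(\mathcal{D})$ of $\Lambda$, where $\mathcal{D}$ is a division algebra. By Morita equivalence, the corresponding isotypic component of $W$ may be replaced by a vector space $E$ over $\mathcal{D}$. Its dimension $N$ is $(n-1)d$, or $n$ for the trivial factor; in particular, $N\ge3$. We extend endomorphisms of $E$ by zero on the other components.

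For a hyperplane $H\subset E$, let $L(H)$ be the largest subspace of $H$ such that every $\xi$ with $\xi(H)=0$ and $\xi(E)\subset L(H)$ is realized. Clearly $L(\gamma H)=\gamma L(H)$ for $\gamma\in\Theta$.

\begin{prop}
\label{prop:elem}
There is a basis of $E$ in which every off-diagonal matrix with a single non-zero entry is realized.
\end{prop}

\begin{proof}
The submodules $W_{B_i}$ have zero intersection, so one of them determines a proper subspace of $E$. This subspace has dimension at least $(n-2)d\ge2$. By Proposition \ref{prop:radical}, the maximum $k$ of the numbers $\dim L(H)$ is at least $2$. Fix a hyperplane $H$ which attains it. By Theorem \ref{thm:span}, the members of the orbit $\Theta H$ have zero intersection.

Suppose that $H_1,H_2\in\Theta H$ and $L(H_1)\not\subset H_2$. We claim that
\begin{equation}
\label{eq:adj}
L(H_2)\cap H_1=L(H_1)\cap H_2 .
\end{equation}
Indeed, consider a map which kills $H_1$ and has image in $L(H_2)\cap H_1$. It factors as $\zeta\xi$, where $\xi$ kills $H_1$ and has image in $L(H_1)$, while $\zeta$ kills $H_2$ and has image in $L(H_2)\cap H_1$. Since $\xi\zeta=0$, the map is realized, by \eqref{eq:comm}. So the left side of \eqref{eq:adj} is contained in the right side. The left side has dimension at least $k-1$, and the right side has dimension $k-1$. The claim follows.

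Choose $H'\in\Theta H$ with $L(H)\not\subset H'$. By \eqref{eq:adj}, the subspace $Z=L(H)\cap L(H')$ has dimension $k-1\ge1$, and $E_0=L(H)+L(H')$ has dimension $k+1$.

Let $H''\in\Theta H$ be a hyperplane not containing $Z$. By \eqref{eq:adj}, the space $L(H'')$ contains both $L(H)\cap H''$ and $L(H')\cap H''$. These subspaces have dimension $k-1$. They are distinct, since otherwise both would equal $Z$. So they span $L(H'')$, and $L(H'')\subset E_0$.

Thus every $\gamma\in\Theta$ satisfies $Z\subset\gamma H$ or $\gamma L(H)\subset E_0$. Both conditions are Zariski closed over $\Q$. One of them therefore holds on a whole subgroup of finite index, namely the one cut out by the identity component of the Zariski closure. By Theorem \ref{thm:span}, that subgroup acts irreducibly on $E$. This rules out the first condition, and the second forces $E_0=E$.

Hence $k=N-1$, which means that $L(H'')=H''$ for all $H''\in\Theta H$. To finish, choose $N$ members of this orbit with zero intersection, and take them as coordinate hyperplanes.
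\end{proof}

\subsection{The arithmetic image}
We will use the following result.

\begin{theorem}[\cite{Va}]
\label{thm:va}
Let $\mathcal{O}$ be an order in a finite-dimensional division algebra over $\Q$. For $N\ge3$ and $m\ge1$, the elementary matrices with off-diagonal entry in $m\mathcal{O}$ generate a subgroup of finite index in $\SL_N(\mathcal{O})$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
\eqref{a1} An order is a finitely generated abelian group. So Proposition \ref{prop:elem} shows that, for each simple factor, $\Theta$ contains all elementary matrices with entries in some $m\mathcal{O}$. These matrices act trivially on the other isotypic components. By Theorem \ref{thm:va}, the group $\Theta$ contains an arithmetic subgroup of $\SL_\Lambda(W)$.

On the other hand, $\Theta$ preserves $H_1(R,\Z)$. Each elementary Nielsen move changes the basis $(dx_i)$ of $P$ by a product of elementary matrices, permutation matrices, and diagonal matrices with entries in $\pm G$. So the reduced norms of elements of $\Aut(F,\pi)$ on $P$ lie in a finite group. The action on $P/W$ is trivial, and hence $\Theta\cap\SL_\Lambda(W)$ has finite index in $\Theta$.

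\eqref{a2} The elementary matrices attached to the non-trivial factors act trivially on the component $H_1(F,\Q)$. So they come from $\IA_n\cap\Aut(F,\pi)$. Since $N\ge3$, their $s$-fold commutators include all elementary matrices with entries in $m^s\mathcal{O}$. Finally, $\Gamma^s(\IA_n)\subset J_n^s$ by \cite{An}, and Theorem \ref{thm:va} applies once more.
\end{proof}

Our results leave several natural problems open.

\begin{question}
\leavevmode
\begin{enumerate}
\item Does Theorem \ref{thm:arith} hold for $n=3$?
\item Let $n\ge4$. If an irreducible representation of $F_n$ has finite orbit under some $J_n^s$, must its projective image be finite?
\item Let $n\ge4$. Is every finite-dimensional representation of $\Aut(F_n)$ trivial on some $J_R^s$?
\end{enumerate}
\end{question}

\end{document}
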